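\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Av}{\mathrm{Av}_\Sigma}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\dv}{\mathrm{div}_\Sigma}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{\large \textbf{ISOPERIMETRY IN HIGH-DIMENSIONAL CUBES AND PRODUCTS OF SPHERES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the dimension-free isoperimetric profile of the cube, and of powers of a round sphere, at every volume below an absolute constant. For the unit cube it is exactly $\pi$ times the Gaussian profile. We also find the asymptotic shape of the isoperimetric regions, and show that their boundaries carry the ambient cohomology in each fixed degree.
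\end{abstract}

\tableofcontents

\section{Introduction}\label{sec: introduction}

Marshall-Stevens and Niu \cite{MN26} have shown that, when the metric may be chosen freely, isoperimetric boundaries realise a great range of topological types and singular sets (see also \cite{N24,MN26b}). Their work starts from the scarcity of closed manifolds whose isoperimetric regions are understood. This scarcity is felt even for the simplest metrics: little is known for cubes, flat tori, or products of round spheres of high dimension. In this paper we keep the standard metric on these spaces and solve the isoperimetric problem in the limit of high dimension, for all volumes below an absolute constant $v_0>0$. For the cube, the result is that in every dimension $d$,
\begin{equation}\label{eq: intro}
\Per(E;(0,1)^d)>\pi\, I_\gamma(|E|)\qquad\text{whenever } 0<|E|\le v_0,
\end{equation}
where $I_\gamma$ is the Gaussian isoperimetric profile, and that \eqref{eq: intro} becomes sharp as $d\to\infty$ \emph{at each such volume} (see Corollary \ref{cor: cube}). The same holds in $(\Sph^m)^d$ for every $m\geq1$, with $\sqrt m$ in place of $\pi$ and with the same $v_0$ (see Theorem \ref{thm: profile}).

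\bigskip

The classical inequality for the cube has $\sqrt{2\pi}$ in place of $\pi$ \cite{BM00,R05}. It recovers Hadwiger's theorem \cite{H72} that half cubes are isoperimetric, and Glaudo \cite{G23} proved that it is not sharp at any other volume, even as $d\to\infty$. Slabs are optimal near half volume \cite{AFM13,G23}, on an interval which Yu \cite{Y26} has shown to be independent of $d$. The three-dimensional problem was settled recently in \cite{O26} (see also \cite{DLL26}). In dimensions $d\geq10$, Milman \cite{M24}, following Pedrosa and Ritor\'e \cite{PR99}, showed that tubes about faces cannot be optimal at all volumes. As far as we know, the limiting profile was not previously known at any volume outside a neighbourhood of $1/2$, for the cube or for powers of any sphere.

\bigskip

The proof also describes the minimisers. As $d\to\infty$, every isoperimetric region of fixed volume $v\le v_0$ approaches a superlevel set of a first eigenfunction that is spread over a diverging number of factors (see Theorem \ref{thm: shape}). As a result, isoperimetric boundaries in these standard metrics are forced to be topologically complicated: they satisfy an analogue of the Lefschetz hyperplane theorem (see Theorem \ref{thm: topology}). No smoothness of the boundary is assumed at any point.

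\subsection{Strategy}

Let $\Sigma$ bound an isoperimetric region in $(\Sph^m)^d$, with unit normal $\nu$, second fundamental form $A$ and mean curvature $H$. Gromov's proof of the L\'evy--Gromov inequality \cite{G80} would give the desired Gaussian bound if $|A|^2+\mathrm{Ric}(\nu,\nu)\ge m$ held everywhere on $\Sigma$. The Ricci curvature only supplies $m-1$, and supplies nothing for the cube. We show that the second fundamental form of a minimiser provides the missing unit.

\bigskip

For small volumes $H$ is large. The main estimate (Proposition \ref{prop: key}) is that the average of $|A|^2$ is then at least $1$, with a remainder that controls the fourth powers of the components of $\nu$. It is a nonlinear version, on a hypersurface, of the integrated Bakry--\'Emery computation behind the sharp logarithmic Sobolev inequality on spheres \cite{BE85,EY87}. In the other direction, some factor is almost unused by $\Sigma$, and testing stability in that factor bounds the average of $|A|^2$ by $1+o(1)$; stability is used in a related way in Gaussian space in \cite{BBJ17}. The remainder must therefore tend to zero. This yields a law of large numbers on $\Sigma$, which turns the averaged bound into one that holds along most normal geodesics, and Gromov's argument then applies.

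\bigskip

Section \ref{sec: profile} carries out this argument. Section \ref{sec: applications} treats the cube in Subsection \ref{subsec: cubes}, the shape of minimisers in Subsection \ref{subsec: shape}, and their topology in Subsection \ref{subsec: topology}.

\subsection{Notation}\label{subsec: notation}

The following conventions and standard results are in force throughout.

\begin{itemize}
\item We fix $m\ge1$ and let $M_d=(\Sph^m)^d$ be the product of $d$ unit spheres, of dimension $n+1=md$. It has non-negative sectional curvature and $\mathrm{Ric}=m-1$. We write $X_i:M_d\to\Sph^m\subset\R^{m+1}$ for the $i$-th projection and $\theta_i\in[0,\pi]$ for the distance from $X_i$ to the north pole. For $d\ge2$ the first two non-zero eigenvalues of the Laplacian are $m$ and $2m$, and the first eigenspace is spanned by the components of the $X_i$.

\item Volume, $\mu$, and perimeter, $\Per$, are both divided by the total volume of $M_d$. The \textbf{isoperimetric profile} is $I_d(v)=\inf\{\Per(E)\,|\,\mu(E)=v\}$. Taking products with $\Sph^m$ gives $I_{d+1}\le I_d$, and we set $I_\infty=\lim_{d\to\infty}I_d$.

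\item The standard Gaussian density and distribution function are $\varphi$ and $\Phi$, and the \textbf{Gaussian profile} is $I_\gamma=\varphi\circ\Phi^{-1}$. Recall that $I_\gamma(v)\sim v\sqrt{2\log(1/v)}$ as $v\to0$. It is known that $I_d\ge\sqrt{2/\pi}\,I_\gamma$ for $m=1$ \cite{BM00} and that $I_d\geq\sqrt{m-1}\,I_\gamma$ for $m\ge2$ \cite{BL96}. In all cases,
\begin{equation}\label{eq: classical}
I_d\ge\sqrt{m/2}\;I_\gamma .
\end{equation}

\item An \textbf{isoperimetric region}, $\Omega$, is a set attaining $I_d(\mu(\Omega))$. These exist for all volumes. We take $\Sigma=\partial\Omega$ to be the support of the perimeter measure and $\Omega$ to be a union of components of $M_d\setminus\Sigma$. By \cite{GMT83,M03}, $\Sigma$ is an analytic hypersurface, $\Reg(\Sigma)$, away from a closed set, $\Sing(\Sigma)$, of dimension at most $n-7$. We write $\nu$ for the outward unit normal, $A=\nabla\nu$, and $H=\mathrm{tr}\,A$, which is constant. The profile $I_d$ is concave, and $H$ lies between its one-sided derivatives at $\mu(\Omega)$ \cite{BP86,B04}.

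\item We write $\Av(u)$ for the average of a function $u$ over $\Sigma$. When working on $\Sigma$, the symbols $\nabla$ and $\Delta$ are intrinsic. By \cite{SZ99,MR02} there are $\zeta_j\in C_c^\infty(\Reg(\Sigma))$ with $0\le\zeta_j\le1$, $\zeta_j\to1$ pointwise, and $\int_\Sigma|\nabla\zeta_j|^2\to0$. Hence $\Av(\dv Y)=0$ for each bounded, locally Lipschitz tangent field $Y$ on $\Reg(\Sigma)$ with integrable divergence. Likewise, the \textbf{stability inequality}
\begin{equation}\label{eq: stability}
\Av\big((|A|^2+m-1)u^2\big)\le\Av\big(|\nabla u|^2\big)
\end{equation}
holds for each bounded, locally Lipschitz $u$ on $\Reg(\Sigma)$ with $\Av(u)=0$.
\end{itemize}

\section{The limiting profile}\label{sec: profile}

This section is devoted to the following theorem.

\begin{theorem}\label{thm: profile}
There is an absolute constant $v_0\in(0,1/4)$ such that, for all $m,d\ge1$, every set $E\subset(\Sph^m)^d$ of finite perimeter with $0<\mu(E)\le v_0$ satisfies
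\[
\Per(E)>\sqrt m\,I_\gamma(\mu(E)).
\]
Moreover, $\lim_{d\to\infty}I_d(v)=\sqrt m\,I_\gamma(v)$ for every $v\in(0,v_0]$.
\end{theorem}

\subsection{Mean curvature and symmetry}

We begin with the easy half of the theorem, which also shows that small minimisers have large mean curvature.

\begin{lemma}\label{lem: upper}
We have $I_\infty\le\sqrt m\,I_\gamma$ on $(0,1)$. For each $\Lambda>0$ there is $v_0\in(0,1/4)$, depending only on $\Lambda$, with the following property. If $0<v\le v_0$ and $d$ is sufficiently large (depending on $v$ and $m$), then every isoperimetric region of volume $v$ in $M_d$ has
\[
\Lambda\sqrt m\le H\le 2\sqrt m\,I_\gamma(v)/v.
\]
\end{lemma}

\begin{proof}
Let $F=\sqrt{(m+1)/d}\,\sum_i\cos\theta_i$. As $d\to\infty$, $F$ converges in law to a standard Gaussian. Also $|\nabla F|^2=\frac{m+1}{d}\sum_i\sin^2\theta_i$ is bounded and converges to $m$ in probability. For $a<b$ the coarea formula gives
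\[
\int_a^bI_\infty\big(\mu(\{F>t\})\big)\,dt\le\int_a^b\Per(\{F>t\})\,dt=\int_{\{a<F<b\}}|\nabla F|\,d\mu .
\]
The function $I_\infty$ is concave, and so continuous on $(0,1)$. Letting $d\to\infty$ we obtain $\int_a^bI_\infty(\Phi(-t))\,dt\le\sqrt m\int_a^b\varphi(t)\,dt$, which proves the first claim.

\bigskip

By concavity,
\[
\frac{I_d(4v)-I_d(v)}{3v}\le H\le\frac{I_d(v)}{v}.
\]
The upper bound for $H$ now follows from the first claim. By the first claim and \eqref{eq: classical}, the left-hand side is at least
\[
\sqrt m\,\frac{I_\gamma(4v)/\sqrt2-I_\gamma(v)}{3v}-o(1)\qquad\text{as } d\to\infty.
\]
The last fraction does not involve $m$, and it tends to infinity as $v\to0$.
\end{proof}

We call an isoperimetric region $\Omega$ \textbf{normalised} if, whenever $\theta_i(x')\le\theta_i(x)$ for all $i$, we have that $x\in\Omega$ implies $x'\in\Omega$, and that $x'\notin\overline\Omega$ implies $x\notin\overline\Omega$. In particular, $\Omega$ is then invariant under the isometries of each factor that fix the poles. The next lemma is a standard use of polarisation (cf.~\cite{BS00,R05}).

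\begin{lemma}\label{lem: symmetry}
Suppose that $v<1/2$ and that all isoperimetric regions of volume $v$ in $M_d$ have $H>0$. Then each of them is normalised after a rotation of the factors.
\end{lemma}

\begin{proof}
Since $|A|^2\ge H^2/n>0$, applying \eqref{eq: stability} to locally constant functions shows that $\Reg(\Sigma)$ is connected. It remains connected after removing a closed set of dimension at most $n-7$. By analyticity, two isoperimetric regions of volume $v$ whose boundaries share an open piece have the same boundary, and they then coincide because $v<1/2$.

\bigskip

Fix $i$ and a unit vector $e\in\R^{m+1}$. Let $\sigma$ be the reflection of the $i$-th factor in $e^\perp$, and let $\Pi=\{X_i\cdot e>0\}$. The set that agrees with $\Omega\cup\sigma\Omega$ in $\Pi$ and with $\Omega\cap\sigma\Omega$ outside $\Pi$ has the same volume as $\Omega$ and no larger perimeter, so it is isoperimetric. Its boundary lies in $\Sigma\cup\sigma\Sigma\cup\partial\Pi$, and no open piece of it lies in $\partial\Pi$ as $H>0$. It therefore shares an open piece with $\Sigma$ or $\sigma\Sigma$, and so the set equals $\Omega$ or $\sigma\Omega$. Hence $1_\Omega-1_{\sigma\Omega}$ does not change sign in $\Pi$. Setting $b_i=\int_\Omega X_i\,d\mu$, we have
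\[
b_i\cdot e=\int_\Pi(1_\Omega-1_{\sigma\Omega})\,X_i\cdot e\,d\mu,
\]
and so $\sigma\Omega\cap\Pi\subset\Omega$ whenever $b_i\cdot e\ge0$. Rotate each factor so that $b_i$ is a non-negative multiple of the north pole. If $x\neq x'$ differ only in the $i$-th factor and $\theta_i(x')\le\theta_i(x)$, we take $e$ in the direction of $X_i(x')-X_i(x)$. Then $x'\in\Pi$, $\sigma x'=x$ and $b_i\cdot e\ge0$, which gives both implications. The general case follows by changing one factor at a time.
\end{proof}

Let $\Omega$ be normalised. Where $\sin\theta_i\ne0$ we set
\[
w_i=\nu\cdot\partial_{\theta_i}\in[0,1],\qquad y_i=\cot\theta_i .
\]
By symmetry, $w_i$ is the length of the $i$-th component of $\nu$, and this component vanishes where $\sin\theta_i=0$. In particular $\Sigma\cap\{\sin\theta_i=0\}$ has zero area, $\sum_iw_i^2=1$, and $w_i\le C\sin\theta_i$ on compact subsets of $\Reg(\Sigma)$. Let $P_i$ be the projection onto the $m-1$ directions of the $i$-th factor orthogonal to $\partial_{\theta_i}$; these directions are tangent to $\Sigma$. For a tangent vector $e$ we have
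\begin{equation}\label{eq: A}
Ae=\nabla_e\nu=\sum_i\big((e\cdot\nabla w_i)\,\partial_{\theta_i}+y_iw_i\,P_ie\big).
\end{equation}
It follows that
\begin{equation}\label{eq: norm A}
|A|^2+m-1=\sum_i\big(|\nabla w_i|^2+(m-1)(1+y_i^2)w_i^2\big).
\end{equation}
We will also use
\begin{equation}\label{eq: theta}
|\nabla\theta_i|^2=1-w_i^2,\qquad\Delta\theta_i=(m-1)y_i-Hw_i .
\end{equation}

\subsection{A lower bound for the curvature}

Define
\[
e_i=\sin\theta_i\,\nabla w_i-w_i\cos\theta_i\,\nabla\theta_i,\qquad\omega=\Big(\sum_i\big(w_i^4+|e_i|^2\big)\Big)^{1/2}.
\]
The function $\omega$ is small when $\nu$ is spread over many factors and each $w_i$ is close to a multiple of $\sin\theta_i$, as happens for the level sets of $\sum_i\cos\theta_i$ at most points.

\begin{proposition}\label{prop: key}
There are absolute constants $\Lambda,c>0$ such that every normalised isoperimetric region in $M_d$ with $H\ge\Lambda\sqrt m$ satisfies
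\[
\Av(|A|^2)\ge1+\frac{c}{(1+H)^2}\,\Av(\omega^2).
\]
\end{proposition}

\begin{proof}
We estimate each summand of \eqref{eq: norm A} separately, and so drop the index $i$. In this proof $C$ denotes an absolute constant.

\bigskip

We first introduce a slow cutoff. Let $\varepsilon=1/10$ and $\delta=\varepsilon/(e^{\pi/(2\varepsilon)}-1)$, and for $w\in[0,1]$ set
\[
\beta(w)=\min\{\varepsilon\log(1+w/\delta),\,\pi/2\},\qquad s(w)=w\cos\beta(w).
\]
For $w\ge\varepsilon$ we have $\beta=\pi/2$ and $s=0$, and there we put $\beta'=s'=0$. Note that $s^2$ is $C^1$. For $w<\varepsilon$ we have $0\le w\beta'\le\varepsilon$, and concavity of $\beta$ gives $\sin\beta\ge w/\varepsilon$. Since $s'=\cos\beta-w\beta'\sin\beta$, for all $w\in[0,1]$ we have
\begin{equation}\label{eq: cutoff}
w\le\sin\beta\le Cw,\qquad1-(s')^2\ge(1-\varepsilon^2)\sin^2\beta,\qquad|ss'-w|\le Cw^3 .
\end{equation}

Now let $\alpha=1/(m+2)$, and consider
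\[
\Psi(\theta,w)=\alpha Hw^3+y\,s(w)^2,\qquad Z=\Psi(\theta,w)\nabla\theta .
\]
By \eqref{eq: theta} and $dy/d\theta=-(1+y^2)$,
\[
\dv Z=\Psi_w\,\nabla w\cdot\nabla\theta-(1+y^2)(1-w^2)s^2+\Psi\big((m-1)y-Hw\big),
\]
where $\Psi_w=3\alpha Hw^2+2yss'$. Completing the square, we find that
\begin{equation}\label{eq: identity}
|\nabla w|^2+(m-1)(1+y^2)w^2=\dv Z+\big|\nabla w-\tfrac12\Psi_w\nabla\theta\big|^2+G,
\end{equation}
with $G=G_0+G_1Hy+G_2y^2+G_3H^2$ and
\begin{align*}
G_0&=(m-1)w^2+(1-w^2)s^2,\\
G_1&=ws^2-(m-1)\alpha w^3-3\alpha(1-w^2)w^2ss',\\
G_2&=(m-1)(w^2-s^2)+(1-w^2)s^2\big(1-(s')^2\big),\\
G_3&=\alpha w^4-\tfrac94\alpha^2(1-w^2)w^4.
\end{align*}
From \eqref{eq: cutoff}, and since $\cos\beta=0$ unless $w<\varepsilon$, we have
\begin{gather*}
G_0\ge mw^2-C_0w^4,\qquad G_3\ge\tfrac14(4m-1)\alpha^2w^4,\\
G_2\ge w^2\sin^2\beta\,\big(m-1+\tfrac12\cos^2\beta\big)\ge\tfrac12s^4,
\end{gather*}
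where $C_0$ is absolute. The choice of $\alpha$ gives $1-3\alpha=(m-1)\alpha$, which cancels the leading term of $G_1$:
\[
G_1=\alpha w^3\Big(-(m-1)\sin^2\beta+3\cos\beta\,\big(w\beta'\sin\beta+w^2s'\big)\Big).
\]
When $\cos\beta\ne0$ we have $w^2\le\varepsilon^2\sin\beta$ and $|s'|\le1$. As $3(\varepsilon+\varepsilon^2)\le1/3$, it follows that
\[
|G_1|\le\alpha w^3\sin\beta\,\big(m-1+\tfrac13\cos\beta\big).
\]
By the Cauchy--Schwarz inequality, $(m-1+\frac13\cos\beta)^2\le m\,(m-1+\frac12\cos^2\beta)$, and so $G_1^2\le m\alpha^2w^4G_2$. Therefore
\[
G_1Hy+\tfrac12G_2y^2+G_3H^2\ge\Big(\frac{4m-1}{4}-\frac m2\Big)\alpha^2H^2w^4\ge\frac{H^2}{36m}\,w^4 .
\]
We choose $\Lambda$ with $\Lambda^2=36(C_0+1)$, and conclude that
\begin{equation}\label{eq: G}
G\ge mw^2+w^4+\tfrac14y^2s^4 .
\end{equation}

Next we multiply \eqref{eq: identity} by $\zeta_j^2$ and integrate. On the support of $\zeta_j$ we have $|Z|\le C_j\sin\theta$, so cutting off near $\{\sin\theta=0\}$ produces no boundary term. Hence
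\[
\int_\Sigma\zeta_j^2\,\dv Z=-2\int_\Sigma\zeta_j\nabla\zeta_j\cdot Z\ge-\frac14\int_\Sigma\zeta_j^2y^2s^4-\int_\Sigma\big(4|\nabla\zeta_j|^2+2\alpha H|\nabla\zeta_j|\big).
\]
The first term on the right is absorbed by the last term of \eqref{eq: G}, and the second tends to zero. Summing over $i$, and using \eqref{eq: norm A} and $\sum_iw_i^2=1$, we obtain
\[
\Av(|A|^2)\ge1+\sum_i\Av\Big(w_i^4+\big|\nabla w_i-\tfrac12\Psi_w(\theta_i,w_i)\nabla\theta_i\big|^2\Big).
\]
Finally, $\frac12\Psi_w-yw=\frac32\alpha Hw^2+y(ss'-w)$, so \eqref{eq: cutoff} gives
\[
|e_i|\le\big|\nabla w_i-\tfrac12\Psi_w(\theta_i,w_i)\nabla\theta_i\big|+C(1+H)w_i^2 .
\]
The proposition follows.
\end{proof}

\subsection{Concentration along the boundary}\label{subsec: concentration}

From now on $v_0$ is the constant given by Lemma \ref{lem: upper} for the $\Lambda$ of Proposition \ref{prop: key}. We fix $v\in(0,v_0]$ and, for each large $d$, an arbitrary isoperimetric region $\Omega=\Omega_d\subset M_d$ of volume $v$. By Lemma \ref{lem: symmetry} we may take it to be normalised. Its mean curvature, $H=H_d$, is bounded independently of $d$. All limits are taken as $d\to\infty$, and constants may depend on $m$ and $v$ but never on $d$.

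\begin{lemma}\label{lem: small}
We have $\Av(|A|^2)\to1$ and $\Av(\omega^2)\to0$.
\end{lemma}

\begin{proof}
Choose $i$ with $\Av(w_i^2)\le1/d$, and write $X=X_i$ and $\bar X=\Av(X)$. The components of $X$ satisfy $\sum_a|\nabla X^a|^2=m-w_i^2$ and
\[
\Delta X=-(m-w_i^2)X-H\,dX(\nu),\qquad|dX(\nu)|=w_i .
\]
Averaging the equation gives $m|\bar X|\le1/d+H/\sqrt d$, so $\bar X\to0$. Applying \eqref{eq: stability} to each component of $X-\bar X$ and summing, we get
\[
(1-|\bar X|)^2\,\Av(|A|^2+m-1)\le m .
\]
Thus $\Av(|A|^2)\le1+o(1)$, and both claims follow from Proposition \ref{prop: key}.
\end{proof}

The next lemma is a law of large numbers. It says that at most points of $\Sigma$ the angles $\theta_i$, weighted by $w_i^2$, are distributed according to the probability measure $\varrho$ on $[0,\pi]$ with density proportional to $\sin^{m+1}\theta$.

\begin{lemma}\label{lem: lln}
Let $q$ be a smooth function on $[0,\pi]$ that is constant near each endpoint. Then
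\[
\Av\bigg(\Big|\sum_iq(\theta_i)w_i^2-\int q\,d\varrho\Big|^2\bigg)\to0 .
\]
\end{lemma}

\begin{proof}
Since $\sum_iw_i^2=1$, we may assume that $\int q\,d\varrho=0$. Then
\[
\chi(\theta)=\frac{1}{\sin^{m+1}\theta}\int_0^\theta q(t)\sin^{m+1}t\,dt
\]
satisfies $\chi'+(m+1)\chi\cot\theta=q$, with $|\chi|\le C\sin\theta$ and $|\chi'|\le C$. Let
\[
S=\sum_iq(\theta_i)w_i^2,\qquad Y=\sum_i\chi(\theta_i)w_i^2\,\nabla\theta_i ,
\]
both of which are locally Lipschitz on $\Reg(\Sigma)$. The $\nabla\theta_i$ are the tangential projections of orthonormal vectors, so $|Y|\le C\omega$ and $|Y|\leq C$. Similarly $|S|\le C$ and, by \eqref{eq: norm A}, $|\nabla S|\le C(1+|A|)$. The definition of $e_i$ gives
\begin{equation}\label{eq: grad w}
\nabla w_i\cdot\nabla\theta_i=y_iw_i(1-w_i^2)+\frac{e_i\cdot\nabla\theta_i}{\sin\theta_i}.
\end{equation}
Together with \eqref{eq: theta}, this shows that
\[
\dv\big(\chi(\theta_i)w_i^2\nabla\theta_i\big)=q(\theta_i)w_i^2+O\big(w_i^3+w_i|e_i|\big).
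\]
Both $\sum_iw_i^3$ and $\sum_iw_i|e_i|$ are at most $\omega$, by Cauchy--Schwarz. Hence $\dv Y=S+O(\omega)$. Multiplying by $S$ and integrating by parts,
\[
\Av(S^2)\le C\,\Av\big((1+|A|)\,\omega\big),
\]
and the right-hand side tends to zero by Lemma \ref{lem: small}.
\end{proof}

For $x\in\Reg(\Sigma)$, let $J(x,t)$ be the Jacobian of the normal exponential map at $\exp_x(t\nu)$. We set it equal to zero beyond the first focal point in either direction.

\begin{proposition}\label{prop: jacobian}
We have $J(x,t)\le e^{Ht}$ for all $x$ and $t$. For each $\tau>0$, uniformly for $|t|\le\tau$,
\[
\Av\big(J(\cdot,t)\big)\le\exp\big(Ht-\tfrac12mt^2\big)+o(1).
\]
\end{proposition}

\begin{proof}
Let $A_t$ be the shape operator of the parallel hypersurface, written in a parallel frame along the normal geodesic from $x$. Before the focal points we have $\partial_t\log J=\mathrm{tr}\,A_t$ and $\partial_tA_t=-(A_t^2+R_t)$, where the curvature term $R_t$ is positive semidefinite with trace $m-1$. Thus
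\begin{equation}\label{eq: log J}
\log J(x,t)=Ht-\Big|\int_0^tk(t')\,dt'\Big|,\qquad k(t)=\Big|\int_0^t\big(|A_{t'}|^2+m-1\big)\,dt'\Big|,
\end{equation}
which proves the first claim.

\bigskip

Fix $\eta\in(0,1/4)$. We have $\int\cot^2\theta\,d\varrho=1/m$, so approximating $\cot\theta$ in $L^2(\varrho)$ gives $p\in C_c^\infty((0,\pi))$ for which $q=2p\cot\theta-p^2$ has $m\int q\,d\varrho\ge1-\eta$. Let $T$ be the restriction to $T_x\Sigma$ of the symmetric form $\sum_ip(\theta_i)w_i\,g_i$, where $g_i$ is the metric of the $i$-th factor. Its operator norm and Hilbert--Schmidt norm satisfy
\[
\|T\|_{\mathrm{op}}\le C\max_iw_i\le C\omega^{1/2},\qquad|T|^2\le m\sum_ip(\theta_i)^2w_i^2 .
\]
By \eqref{eq: A} and \eqref{eq: grad w},
\[
\langle A,T\rangle=\sum_ip(\theta_i)w_i\big(\nabla w_i\cdot\nabla\theta_i+(m-1)y_iw_i\big)=m\sum_ip(\theta_i)y_iw_i^2+O(\omega).
\]
Hence $2\langle A,T\rangle-|T|^2\ge m\sum_iq(\theta_i)w_i^2-C\omega$. By Lemmas \ref{lem: small} and \ref{lem: lln}, outside a proportion $o(1)$ of $\Sigma$ we therefore have
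\begin{equation}\label{eq: good}
\|T\|_{\mathrm{op}}\le\eta,\qquad2\langle A,T\rangle-|T|^2\ge1-2\eta .
\end{equation}

Let $x$ satisfy \eqref{eq: good}, and extend $T$ by parallel transport along the normal geodesic. Since $A_t^2+R_t$ is positive semidefinite, we have $|\langle A_t-A,T\rangle|\le\eta\,k(t)$. Consequently,
\[
|A_t|^2+m-1\ge2\langle A_t,T\rangle-|T|^2+m-1\ge m-2\eta-2\eta\,k(t).
\]
The left-hand side is the derivative of $k$ with respect to $|t|$, so
\[
k(t)\ge(m-2\eta)\,\frac{1-e^{-2\eta|t|}}{2\eta}.
\]
By \eqref{eq: log J}, $\log J(x,t)\le Ht-\frac12mt^2+C_\tau\eta$ for $|t|\le\tau$, where $C_\tau$ depends only on $m$ and $\tau$. We average over $\Sigma$, using the first claim on the exceptional set, and let $d\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: profile}}\label{subsec: proof}

\begin{proof}
We keep the setting of Subsection \ref{subsec: concentration} and write $z=\Phi^{-1}(v)$. Let $f=f_d$ be the signed distance to $\Sigma$, negative in $\Omega$. As observed in \cite{G80}, every nearest point of $\Sigma$ to a point of $M_d\setminus\Sigma$ is regular, because the tangent cone there lies in a half-space and is thus a hyperplane. The area formula then gives, as in \cite{HK78},
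\begin{equation}\label{eq: HK}
\mu(\{a<f<b\})\le I_d(v)\int_a^b\Av\big(J(\cdot,t)\big)\,dt\qquad\text{for all }a<b.
\end{equation}
Since $|\nabla f|=1$ almost everywhere, the Poincar\'e inequality gives $\mathrm{Var}(f)\le1/m$. Since $\mu(\{f<0\})=v$, the means of the $f_d$ are then bounded, and their laws are tight.

\bigskip

Pass to a subsequence along which these laws converge and $H_d\to-\sqrt m\,z'$ for some $z'\in\R$. By \eqref{eq: HK} and Proposition \ref{prop: jacobian}, the limit law has a density bounded above by
\[
I_\infty(v)\exp\big(-\sqrt m\,z't-\tfrac12mt^2\big)=\kappa\sqrt m\,\varphi(z'+\sqrt m\,t),\qquad\kappa=\frac{I_\infty(v)}{\sqrt m\,\varphi(z')}.
\]
It gives mass $v$ to $(-\infty,0)$ and mass $1-v$ to $(0,\infty)$. Hence $v\le\kappa\Phi(z')$ and $1-v\le\kappa(1-\Phi(z'))$, that is,
\[
\frac{I_\infty(v)}{\sqrt m}\ge\max\bigg\{\frac{v\,\varphi(z')}{\Phi(z')},\ \frac{(1-v)\,\varphi(z')}{1-\Phi(z')}\bigg\}.
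\]
The first entry is strictly decreasing in $z'$, the second is strictly increasing, and both equal $\varphi(z)=I_\gamma(v)$ when $z'=z$. Comparing with Lemma \ref{lem: upper}, we conclude that
\[
I_\infty(v)=\sqrt m\,I_\gamma(v),\qquad z'=z,\qquad\kappa=1 .
\]
A probability density bounded above by another one is equal to it. As the subsequence was arbitrary, we have also shown that
\begin{equation}\label{eq: law}
H_d\to-\sqrt m\,z,\qquad\sqrt m\,f_d+z\ \text{ converges in law to a standard Gaussian.}
\end{equation}

It remains to prove that $I_d(v)>I_\infty(v)$ for all $d$. Since $I_d$ is non-increasing in $d$, it suffices to show that $I_{d+1}(v)<I_d(v)$ for all large $d$. If this failed, $\Omega\times\Sph^m$ would be isoperimetric in $M_{d+1}$. The components of $X_{d+1}$ have zero average on its boundary, and applying \eqref{eq: stability} to them gives $\Av(|A|^2)\le1$. This contradicts Proposition \ref{prop: key}, since $\omega>0$.
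\end{proof}

\begin{remark}
The constant $v_0$ produced by the proof is effective but extremely small, and we do not know its optimal value. Some restriction on the volume is necessary. For $m=1$, the product of a half circle with $M_{d-1}$ has $\mu=1/2$ and $\Per=1/\pi$, which is less than $I_\gamma(1/2)=1/\sqrt{2\pi}$.
\end{remark}

\section{Applications}\label{sec: applications}

We now draw consequences for the cube, and for the geometry and topology of the isoperimetric regions themselves.

\subsection{Cubes}\label{subsec: cubes}

Here $|E|$ is Lebesgue measure and $\Per(E;(0,1)^d)$ is the Euclidean perimeter relative to the open cube.

\begin{corollary}\label{cor: cube}
For every $d\geq1$ and every $E\subset(0,1)^d$ with $0<\min\{|E|,1-|E|\}\le v_0$,
\[
\Per(E;(0,1)^d)>\pi\,I_\gamma(|E|).
\]
For each $v$ with $0<\min\{v,1-v\}\le v_0$, the least relative perimeter of a set of volume $v$ in $(0,1)^d$ converges to $\pi I_\gamma(v)$ as $d\to\infty$.
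\end{corollary}

\begin{proof}
By taking complements we may assume that the volume is at most $v_0$. Let $m=1$. The map $(\theta_1,\dots,\theta_d)/\pi$ takes $M_d$ to $[0,1]^d$, and the preimage $\tilde E$ of $E$ satisfies $\mu(\tilde E)=|E|$ and $\pi\Per(\tilde E)=\Per(E;(0,1)^d)$. The inequality thus follows from Theorem \ref{thm: profile}. So does the convergence, because normalised isoperimetric regions in $M_d$ are preimages of this form.
\end{proof}

\subsection{Asymptotic shape}\label{subsec: shape}

Equality in the limit determines the minimisers, up to a choice of weights.

\begin{theorem}\label{thm: shape}
Fix $m\ge1$ and $v\in(0,v_0]$, and let $\Omega_d\subset M_d$ be isoperimetric regions of volume $v$. Their mean curvatures converge to $-\sqrt m\,\Phi^{-1}(v)$. After rotating the factors, there are unit vectors $a=a(d)\in\R^d$ with $\max_i|a_i|\to0$ such that
\[
\mu\bigg(\Omega_d\,\triangle\,\Big\{\sqrt{m+1}\,\sum_ia_i\cos\theta_i>-\Phi^{-1}(v)\Big\}\bigg)\to0 .
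\]
\end{theorem}

\begin{proof}
We normalise $\Omega_d$ and use the notation of Subsection \ref{subsec: proof}. The first claim is part of \eqref{eq: law}. Write $f=\bar f+\ell+r$, where $\bar f$ is the mean of $f$ and $\ell$ is its projection to the first eigenspace. Since $\mathrm{Var}(f)\le1/m$, \eqref{eq: law} implies that $\sqrt m\,\bar f\to-z$ and $\mathrm{Var}(f)\to1/m$. On the other hand,
\[
1=\int|\nabla f|^2\,d\mu\ge m\,\mathrm{Var}(f)+m\int r^2\,d\mu,
\]
so $r\to0$ in $L^2(\mu)$. By symmetry, $\ell$ is a linear combination of the $\cos\theta_i$. There are therefore unit vectors $a\in\R^d$ such that
\begin{equation}\label{eq: linear}
\sqrt m\,f+z+\sqrt{m+1}\,\sum_ia_i\cos\theta_i\to0\qquad\text{in }L^2(\mu).
\end{equation}
As $\Omega_d=\{f<0\}$ and the limit law of $f$ has no atoms, this gives the stated convergence of sets.

\bigskip

To bound the weights, let $\nabla_if$ be the $i$-th component of the gradient of $f$ in $M_d$. Integrating by parts in that factor gives $|\int f\cos\theta_i\,d\mu|\le\int|\nabla_if|\,d\mu$. At almost every point, $|\nabla_if|$ equals the value of $w_i$ at the nearest point of $\Sigma$, because a geodesic in a product has constant speed in each factor. Arguing as for \eqref{eq: HK} and using $J\le e^{Ht}$, for each $\tau>0$ we get
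\[
\int|\nabla_if|\,d\mu\le\mu(\{|f|>\tau\})+2\tau e^{H\tau}I_d(v)\,\Av(\omega^{1/2}).
\]
The right-hand side does not depend on $i$. By tightness and Lemma \ref{lem: small}, it tends to zero as $d\to\infty$ and then $\tau\to\infty$. With \eqref{eq: linear}, this shows that $\max_i|a_i|\to0$.
\end{proof}

\subsection{Topological types}\label{subsec: topology}

Although Theorem \ref{thm: shape} gives only convergence in measure, the control of the distance function in \eqref{eq: linear} is enough to detect topology. We use \v Cech cohomology with real coefficients, since the boundaries may be singular.

\begin{theorem}\label{thm: topology}
Fix $m,k\ge1$ and $v\in(0,v_0]$. If $d$ is sufficiently large, then for every isoperimetric region $\Omega\subset M_d$ of volume $v$ the restriction map
\[
H^j(M_d)\to H^j(\partial\Omega)
\]
is injective for all $j\le km$. In particular, $\dim H^{jm}(\partial\Omega)\ge\binom dj$ for all $j\le k$.
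\end{theorem}

\begin{proof}
It suffices to consider an arbitrary sequence of normalised regions $\Omega=\Omega_d$. We claim that, for $d$ large and every $S\subset\{1,\dots,d\}$ with $k$ elements,
\begin{equation}\label{eq: skeleta}
\{\theta_i=0\text{ for all }i\notin S\}\subset\Omega,\qquad\{\theta_i=\pi\text{ for all }i\notin S\}\subset M_d\setminus\overline\Omega .
\end{equation}
Let $U=\{\theta_i>\pi-1/k\text{ for all }i\in S\}$, whose volume $u>0$ depends only on $m$ and $k$. The terms with $i\in S$ in the sum in \eqref{eq: linear} tend to zero uniformly. The remaining terms are independent of the event $U$ and, multiplied by $\sqrt{m+1}$, their sum converges in law to a standard Gaussian. This convergence is uniform in $S$ because $\max_i|a_i|\to0$. Hence
\[
\mu(U\cap\{f<-1\})\to u\,\Phi(z-\sqrt m)>0
\]
uniformly in $S$. For large $d$ there is thus a point of $U$ with $f<-1$. It lies within distance $1$ of a point with $\theta_i=\pi$ for all $i\in S$, and the latter point therefore belongs to $\Omega$. As $\Omega$ is normalised, the first inclusion in \eqref{eq: skeleta} follows. The second is proved in the same way, with the poles exchanged and $\{f>1\}$ in place of $\{f<-1\}$.

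\bigskip

By the K\"unneth formula, a class in $H^j(M_d)$ with $j\le km$ is determined by its restrictions to either of the two families of subproducts in \eqref{eq: skeleta}. So $H^j(M_d)$ injects into both $H^j(\overline\Omega)$ and $H^j(M_d\setminus\Omega)$. Suppose that $\xi\in H^j(M_d)$ restricts to zero on $\partial\Omega$. The Mayer--Vietoris sequence provides $\xi'\in H^j(M_d)$ that agrees with $\xi$ on $\overline\Omega$ and vanishes on $M_d\setminus\Omega$. The two injections give $\xi'=\xi$ and $\xi'=0$, and so $\xi=0$.
\end{proof}

\begin{remark}
For $m=1$, the boundary of a slab, or of a tube about a coordinate subtorus, fails the conclusion of Theorem \ref{thm: topology} already in degree one. So at each fixed volume $v\le v_0$, none of the classical candidates has even the correct topological type once the dimension is large.
\end{remark}

\begin{remark}
Two questions are left open. We do not show that the weights in Theorem \ref{thm: shape} can be taken to be equal. Also, the model hypersurfaces $\{\sum_i\cos\theta_i=c\}$ acquire conical singularities whenever $c$ is a critical value other than $\pm d$. This suggests that singularities, which are produced in \cite{MN26} by a choice of metric, also occur in $(\Sph^m)^d$ at special volumes. Our estimates hold across the singular set, but do not decide whether it is empty.
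\end{remark}

\end{document}
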